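\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathcal U}
\newcommand{\tB}{\widetilde B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Theta bases for upper cluster algebras}
\author{Claude}
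\date{Autonomous unpublished manuscript}

\begin{abstract}
Every upper cluster algebra of full rank has a basis of theta functions. In particular, it has a basis that contains the cluster monomials and has nonnegative structure constants. We prove this without assuming a reddening sequence, a categorification, or finite generation. We also give a necessary and sufficient condition for the Fock--Goncharov duality conjecture to hold.
\end{abstract}

\maketitle

\section{Introduction}

Cluster algebras were invented in order to describe canonical bases. Fock and Goncharov~\cite{FG} conjectured that the \emph{upper cluster algebra}~$\UU$ of~\cite{BFZ} has such a basis, indexed by all points of a lattice. This is false in general~\cite{GHK}. Gross, Hacking, Keel and Kontsevich~\cite{GHKK} attached to each lattice point a formal series, its \emph{theta function}. They showed that those theta functions which are Laurent polynomials span an algebra lying between the cluster algebra and~$\UU$. They also proved that this algebra is all of~$\UU$ under additional hypotheses, such as the existence of a reddening sequence. To our knowledge, the general case has remained open.

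The \emph{universal quivers} of Fomin, Igusa and Lee~\cite{FIL} show how much such hypotheses leave out. Up to mutation, an $n$-universal quiver contains every quiver with $n$ vertices. For large~$n$ it has neither a reddening sequence nor a Hom-finite additive categorification, and yet it may come from a plabic graph. A theory that covers these examples has to work for all quivers.

Our main result, stated in Section~\ref{sec:theta}, is that the polynomial theta functions form a basis of~$\UU$ for \emph{every} skew-symmetrizable seed of full rank. This includes principal coefficients for an arbitrary exchange matrix. The rank condition cannot be dropped, see Example~\ref{ex:333}.

The main tool is developed in Section~\ref{sec:curves}. We show that each coefficient of a theta function, and hence of a cluster variable, is the number of solutions of an explicit system of equations. The solutions describe rational curves on a dual cluster variety. In Section~\ref{sec:newton}, we restrict elements of~$\UU$ to such curves and deduce the main result.

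In Section~\ref{sec:duality}, we prove that the Fock--Goncharov conjecture holds if and only if some element of~$\UU$ has the origin in the interior of its Newton polytope. As a consequence, it holds for every quiver with a Jacobi-finite nondegenerate potential. Section~\ref{sec:variations} treats non-invertible frozen variables, $\mathcal X$-varieties, and quantization.

\section{Theta functions}
\label{sec:theta}

We first recall what we need from~\cite{GHKK}. We write $\la\,,\ra$ for the dot product, $\alpha_i$ for the unit vectors, and $\NN=\ZZ_{\ge0}$. Vectors are compared coordinatewise. For $e\in\NN^n$, we set $|e|=\sum e_i$ and $e!=\prod e_i!$. The set of exponents of a series~$f$ is $\supp f$, and its convex hull is $\Newt f$.

\begin{definition}
Let $B=(b_{ij})$ be an $n\times n$ integer matrix, and let $D=\operatorname{diag}(d_1,\dots,d_n)$, with $d_i\in\ZZ_{>0}$, be such that $DB$ is skew-symmetric. Put $\omega(\gamma,\gamma')=\la D\gamma,B\gamma'\ra$. Let $\tB$ be an $m\times n$ integer matrix with top block~$B$. We assume that $\tB$ has \emph{full rank}~$n$, and set $\hat y_i=x^{\tB\alpha_i}$.

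The \emph{upper cluster algebra} $\UU$ consists of the elements of $\ZZ[x_1^{\pm1},\dots,x_m^{\pm1}]$ which remain Laurent polynomials after any sequence of mutations of the seed $(x,\tB)$. Thus the frozen variables $x_{n+1},\dots,x_m$ are invertible.
\end{definition}

\begin{definition}
A \emph{wall} is a pair $(\mathfrak d,1+y^\gamma)$, where $0\ne\gamma\in\NN^n$ and $\mathfrak d$ is a rational polyhedral cone spanning the hyperplane $(D\gamma)^\perp\subset\RR^n$. Let $\nu_\gamma$ be the primitive integer vector in the direction of~$D\gamma$. Crossing the wall from the side $\la D\gamma,\cdot\,\ra>0$ to the other side acts by
\[
x^gy^e\longmapsto x^gy^e(1+y^\gamma)^{\la\nu_\gamma,\,g+Be\ra}\qquad(g\in\ZZ^n,\ e\in\NN^n).
\]
The \emph{cluster scattering diagram} of~$B$ is a multiset of walls, finitely many for each~$\gamma$, for which the composition of crossings along any generic loop is trivial. It consists of the $n$ walls $(\alpha_i^\perp,1+y_i)$ and of walls with $B\gamma\notin\mathfrak d$. It exists and is unique up to equivalence \cite[Theorems 1.12 and 1.13]{GHKK}.
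\end{definition}

\begin{definition}
Let $g\in\ZZ^n$, and let $p\in\RR^n$ be generic. A \emph{broken line} for $g$ with endpoint~$p$ is a path
\begin{equation}
\label{eq:line}
q(\tau)=p+\tau g+\sum_j\min(\tau,\tau_j)\,B\beta_j\qquad(\tau\ge0)
\end{equation}
that avoids the boundaries of walls and the intersections of non-parallel walls, together with a finite set of \emph{bends}. The $j$th bend consists of a wall $(\mathfrak d_j,1+y^{\gamma_j})$, crossed transversally at the time $\tau_j>0$, and a vector
\[
\beta_j=k_j\gamma_j,\qquad k_j\in\ZZ,\quad 1\le k_j\le N_j=|\la\nu_{\gamma_j},q'(\tau_j)\ra|.
\]
Each crossing of a wall carries at most one bend. (Our time runs opposite to that in~\cite{GHKK}.) The \emph{degree} of the broken line is $e=\sum\beta_j$, and its weight is $\prod\binom{N_j}{k_j}\,y^e$. The sum of all weights is a power series $F_{g,p}=F^B_{g,p}$ with constant term~$1$.

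We write $F_{g,+}$ (resp., $F_{g,-}$) when all coordinates of $p$ are positive (resp., negative). For $u\in\ZZ^m$ with first $n$ coordinates~$g$, the \emph{theta function} $\vartheta_u$ is $x^uF_{g,+}(\hat y)$. Let $\Theta\subset\ZZ^m$ be the set of those $u$ for which $F_{g,+}$ is a polynomial.
\end{definition}

We will use the following facts \cite[Sections 3, 4 and 7]{GHKK}.

\begin{itemize}
\item[(T1)] The series $x^gF_{g,p'}$ is obtained from $x^gF_{g,p}$ by crossing the walls along a generic path from $p$ to~$p'$. So the coefficient $[y^e]F_{g,p}$ is defined, and is locally constant, on the set of \emph{$e$-generic} points~$p$, those with $\la D\gamma,p\ra\ne0$ for all $0\ne\gamma\in\NN^n$ with $\gamma\le e$.
\item[(T2)] For $u\in\Theta$, the theta function $\vartheta_u$ lies in~$\UU$ and has nonnegative coefficients in every seed. These elements include all cluster monomials. They span a subring, with nonnegative structure constants. Neither this set of elements nor the condition $\Theta=\ZZ^m$ depends on the initial seed.
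\end{itemize}
Bends are transversal and occur at interior points of walls, so they persist when the endpoint is moved slightly. All weights are positive. Hence a path with admissible bends, of degree~$e$ and with endpoint~$p$, shows that $e\in\supp F_{g,p'}$ for every $e$-generic point $p'$ near~$p$.

We can now state the main theorem.

\begin{theorem}
\label{th:main}
For any matrix $\tB$ of full rank, the theta functions $\vartheta_u$, $u\in\Theta$, form a $\ZZ$-basis of~$\UU$. If $\vartheta_u$ occurs in the expansion of $f\in\UU$, then $\Newt\vartheta_u\subset\Newt f$.
\end{theorem}

\begin{remark}
The basis property is known for seeds with a reddening sequence and, more generally, for seeds with a large cluster complex \cite[Section~8]{GHKK}; see also~\cite{Qin}. It is also known for the Markov quiver~\cite{Zhou} and for quivers from surfaces~\cite{MQ}. For an element $f$ that is already known to be a finite sum of theta functions, the inclusion of Newton polytopes follows from the valuative independence theorem of Cheung, Magee, Mandel and Muller~\cite{CMMM}. What has to be excluded is that $f\in\UU$ is an infinite sum of theta functions, or involves theta functions with infinitely many terms.
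\end{remark}

\begin{example}[cf.\ \cite{GHK}]
\label{ex:333}
Take the oriented triangle with triple arrows, with principal coefficients $x_4,x_5,x_6$. The exchange binomials are
\[
x_2^3+x_4x_3^3,\qquad x_3^3+x_5x_1^3,\qquad x_1^3+x_6x_2^3.
\]
The series $\vartheta_u$ is homogeneous of degree $u_1+u_2+u_3$ in $x_1,x_2,x_3$. Suppose that this degree is~$0$ and that $u\in\Theta$. Write $\vartheta_u=G/(x_1^{a_1}x_2^{a_2}x_3^{a_3})$, where $G$ is a form of degree $a_1+a_2+a_3$ not divisible by $x_1$, $x_2$ or~$x_3$. If $a_i>0$, then $G|_{x_i=0}$ is divisible by the $a_i$th power of the $i$th binomial. Thus $3a_i\le a_1+a_2+a_3$ for all~$i$, so the $a_i$ have a common value $a\ge0$. Comparing the coefficients of $x_1^{3a},x_2^{3a},x_3^{3a}$ in~$G$ gives $(x_4x_5x_6)^a=1$. Hence $a=0$ and $u_1=u_2=u_3=0$. In particular, $\Theta\ne\ZZ^6$.

Without coefficients, the upper cluster algebra of this quiver contains the element $(x_1^3+x_2^3+x_3^3)/(x_1x_2x_3)$ of degree~$0$, see~\cite{MM}. It is not a combination of specialized polynomial theta functions. So Theorem~\ref{th:main} needs the rank condition.
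\end{example}

The proof of Theorem~\ref{th:main} occupies the next two sections.

\section{Counting rational curves}
\label{sec:curves}

Let $K$ be the field of complex Puiseux series in~$\varepsilon$, with its valuation $\val$. Let $T=(\CC^*)^n$. Fix $g\in\ZZ^n$ and $0\ne e\in\NN^n$. Let $E$ be a set whose elements $s$ are colored by $i(s)\in\{1,\dots,n\}$, with $e_i$ elements of color~$i$.

\begin{theorem}
\label{th:count}
There is a nonempty Zariski open set $T^\circ\subset T$ with the following property. Let $t\in T^\circ(K)$ be such that $p=\val t$ is $e$-generic. Then $e!\,[y^e]F_{g,p}$ is the number of solutions of the system
\begin{equation}
\label{eq:bethe}
t_{i(s)}\;a_s^{\,g_{i(s)}}\prod_{s'\ne s}(a_s-a_{s'})^{b_{i(s)i(s')}}=-1\qquad(s\in E)
\end{equation}
in distinct nonzero elements $a_s\in K$ of positive valuation.
\end{theorem}

Every $p\in\QQ^n$ is the valuation of a point of $T^\circ(K)$. Inverting both sides of~\eqref{eq:bethe}, we recover the symmetry
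\begin{equation}
\label{eq:minus}
F^{-B}_{-g,-p}=F^B_{g,p}.
\end{equation}

\begin{example}
For the Kronecker quiver ($b_{12}=2$, $b_{21}=-2$) and $e=(1,1)$, the system is
\[
t_1a_1^{g_1}(a_1-a_2)^2=t_2a_2^{g_2}(a_2-a_1)^{-2}=-1.
\]
For $g=(-1,1)$, its only solution is $a_2=-t_2/(1-t_1t_2)^2$, $a_1=t_1t_2a_2$. This agrees with $F_{g,+}=1+y_1+y_1y_2$. For $g=(-2,2)$, both equations involve only $a_1/a_2$, and there is no solution for generic~$t$. This agrees with $F_{g,+}=(1+y_1+y_1y_2)^2-2y_1y_2$.
\end{example}

\begin{remark}
Keel and Yu~\cite{KY} express theta functions through counts of non-archimedean curves when the underlying log Calabi--Yau variety is affine. Virtual counts are available more generally~\cite{GPS,AG}. We need actual curves, and we cannot assume affineness. Its place is taken by Lemma~\ref{lem:bubble} below. Equations of Bethe ansatz type similar to~\eqref{eq:bethe} were related to cluster mutations in~\cite{BPZ}.
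\end{remark}

Our starting point is a known formula, with signs, for the coefficient in question.

\begin{definition}
\label{def:tree}
Let $\pi$ be a partition of $E$ into monochromatic blocks. A block $s\in\pi$ has a color $i(s)$, a size~$w_s$, and a \emph{charge} $\gamma_s=w_s\alpha_{i(s)}$. For $A\subset\pi\sqcup\{0\}$, let $\gamma_A$ be the total charge of the blocks in~$A$. Put
\[
\mu(\pi)=\prod_{s\in\pi}(-1)^{w_s-1}(w_s-1)!\,.
\]

A \emph{tree} on $\pi$ is a rooted binary tree with leaf set $\pi\sqcup\{0\}$ whose internal vertices $v$ carry depths $\ell_v>0$, strictly increasing away from the root. Write $s\wedge s'$ for the last common ancestor of two leaves. The tree \emph{solves} $\tilde p\in\QQ^\pi$ if
\begin{equation}
\label{eq:trop}
\tilde p_s+g_{i(s)}\,\ell_{s\wedge0}+\sum_{s'\in\pi,\ s'\ne s}(B\gamma_{s'})_{i(s)}\,\ell_{s\wedge s'}=0\qquad(s\in\pi).
\end{equation}
Let $A_v$ and $A'_v$ be the leaf sets of the two branches at~$v$, with $0\notin A_v$. Set $\delta_v=1$ if $0\in A'_v$, and $\delta_v=0$ otherwise. The \emph{multiplicity} of the tree is
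\[
\mult=\prod_v\bigl|\la D\gamma_{A_v},\,B\gamma_{A'_v}+\delta_vg\ra\bigr|\Big/\prod_{s\in\pi}d_{i(s)}w_s\,.
\]
\end{definition}

\begin{theorem}[{\cite[Section~3]{Man}; cf.\ \cite{GPS,AB}}]
\label{th:trees}
Let $p$ be $e$-generic. For each~$\pi$, choose a generic $\tilde p\in\QQ^\pi$ sufficiently close to $(p_{i(s)})_{s\in\pi}$. Then
\[
e!\,[y^e]F_{g,p}=\sum_\pi\mu(\pi)\sum_{\text{trees on $\pi$ solving $\tilde p$}}\mult.
\]
\end{theorem}

In the language of~\cite{Man}, a tree solving $\tilde p$ is a tropical disk ending at~$p$. It has one leg of direction~$g$ and, for each block~$s$, a leg of direction $B\gamma_s$ in a generic translate of~$\alpha_{i(s)}^\perp$. There, a leg of color $i$ and size~$w$ carries the factor $(-1)^{w-1}/(d_iw^2)$, and one divides by the number of symmetries of the legs. Summing over set partitions instead multiplies the factor of each leg by~$w!$, and the total by~$e!$.

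We will show that each inner sum counts solutions of~\eqref{eq:bethe} that are constant on the blocks of~$\pi$. The difficulty is that unknowns of the same color share a parameter, so solutions could escape or become multiple. The next three lemmas serve to rule this out. In them, \emph{we assume that $B$ is invertible}. Then $\Omega(u,u')=\la DB^{-1}u,u'\ra$ is a symplectic form on~$\CC^n$, and $\Omega(B\gamma,\cdot\,)=\la D\gamma,\cdot\,\ra$.

\begin{definition}
For $u\in\ZZ^n$, write $z^u=(z^{u_i})\in T$ if $z\in\CC^*$, and $x^u=\prod x_i^{u_i}$ if $x\in T$. Let $h\in\ZZ^n$, and let $\gamma_1,\dots,\gamma_k\in\NN^n$ be nonzero. A \emph{curve} of type $(h;\gamma_1,\dots,\gamma_k)$ consists of a point $x\in T$ and distinct $c_1,\dots,c_k\in\CC^*$ such that the rational map $\psi(z)=x\,z^h\prod_j(z-c_j)^{B\gamma_j}$ satisfies
\begin{equation}
\label{eq:curve}
\psi^{D\gamma_j}(c_j)=\pm1\qquad(j=1,\dots,k).
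\end{equation}
Note that $\psi^{D\gamma_j}$ has no zero or pole at~$c_j$, since $\omega(\gamma_j,\gamma_j)=0$. Let $\kappa_j$ be its logarithmic derivative at~$c_j$. Let $\psi_j\in T$ be the value of $(z-c_j)^{-B\gamma_j}\psi(z)$ at~$c_j$, and let $\psi_0\in T$ be the value of $z^{-h}\psi(z)$ at~$0$.

A \emph{deformation} of a curve is a solution $\delta=(\delta\log x,\delta c)$ of the linearized equations~\eqref{eq:curve}. In terms of the function
\[
\sigma_\delta(z)=\delta\log\psi(z)=\delta\log x-\sum_j\frac{\delta c_j}{z-c_j}\,B\gamma_j\,,
\]
these equations say that $\la D\gamma_j,\sigma_\delta(z)\ra$ takes the value $-\kappa_j\,\delta c_j$ at $z=c_j$.
\end{definition}

\begin{lemma}
\label{lem:constant}
For any two deformations of a curve, $\Omega(\sigma_\delta(z),\sigma_{\delta'}(z))$ does not depend on~$z$.
\end{lemma}

\begin{proof}
This rational function is regular away from the~$c_j$, including at infinity. It has no double pole at~$c_j$, because $\Omega$ is alternating. Its residue there is $\kappa_j(\delta c_j\,\delta'c_j-\delta'c_j\,\delta c_j)=0$.
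\end{proof}

In the next two proofs we use generic smoothness in the following form. If a constructible set of curves projects onto a dense subset of a subvariety $Y\subset T$, then it contains a holomorphic family $(x,c(x))$ over a small open subset of~$Y$.

\begin{lemma}
\label{lem:bubble}
Let $\gamma=\sum\gamma_j$. Assume that $\omega(\gamma,\gamma_j)=0$ for all~$j$, and that the $\gamma_j$ are not all proportional. Then the set of points $x$ that occur in curves of type $(0;\gamma_1,\dots,\gamma_k)$ is stable under the subtorus $\{z^{B\gamma}\}$, and has dimension at most $n-2$.
\end{lemma}

\begin{proof}
The subtorus does not affect the equations~\eqref{eq:curve}. Their product gives $x^{D\gamma}=\pm1$. If the dimension were $n-1$, we would have a holomorphic family of curves over an open piece of this hypersurface. Since $\psi^{D\gamma}=x^{D\gamma}$, the deformations in this family have $\sigma_\delta(z)\in(D\gamma)^\perp$. They span this hyperplane at $z=\infty$, hence for all large~$z$.

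Translating all the $c_j$ at once is another deformation~$\delta'$, and $\sigma_{\delta'}=-\sum B\gamma_j/(z-c_j)$ vanishes at infinity. By Lemma~\ref{lem:constant}, $\sigma_{\delta'}(z)$ is $\Omega$-orthogonal to $(D\gamma)^\perp$, so it is proportional to~$B\gamma$. Taking residues, we find that every $\gamma_j$ is proportional to~$\gamma$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:generic}
Fix a type and a closed subset $Z_0\subsetneq T$. For $j=1,\dots,k$, fix a closed subset $Z_j\subset T$ of dimension at most $n-2$ that is stable under $\{z^{B\gamma_j}\}$. Then, for $x$ outside a proper closed subset of~$T$, every curve $(x,c)$ of this type has the following properties:
\begin{itemize}
\item[(a)] the only deformation with $\delta\log x=0$ is zero;
\item[(b)] $\psi_j\notin Z_j$ for $j=0,\dots,k$;
\item[(c)] $\kappa_j\ne0$ for $j=1,\dots,k$.
\end{itemize}
\end{lemma}

\begin{proof}
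Otherwise one of these conditions fails on a whole holomorphic family over an open subset of~$T$. Let $V\cong\CC^n$ be the tangent space at a point of this family. By Lemma~\ref{lem:constant}, the map $\delta\mapsto\sigma_\delta(z)$ is a symplectic isomorphism $V\to\CC^n$ for every $z\notin\{c_1,\dots,c_k\}$.

(a) If $\delta'\log x=0$, then $\sigma_{\delta'}(z)$ is orthogonal to $\sigma_\delta(z)$ for all $\delta\in V$. So $\sigma_{\delta'}=0$, and $\delta'=0$.

(b) Since $\sigma_\delta(0)=\delta\log\psi_0$, the map $x\mapsto\psi_0$ has rank~$n$, and cannot land in~$Z_0$. Now let $j\ge1$, $u=B\gamma_j$, and $V'=\{\delta\in V:\delta c_j=0\}$. The symplectic form has rank at least $n-2$ on~$V'$. For $\delta\in V'$, the function $\sigma_\delta$ is regular at~$c_j$, with value $\delta\log\psi_j\in(D\gamma_j)^\perp$. The restriction of $\Omega$ to this hyperplane has kernel~$\CC u$. By Lemma~\ref{lem:constant}, the vectors $\delta\log\psi_j$ and~$u$ span the hyperplane. Hence the map $(x,z)\mapsto\psi_j\,z^u$ has rank at least $n-1$, and cannot land in~$Z_j$.

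(c) Suppose that $\kappa_j$ vanishes on the family, and put $\zeta=z-c_j$. Then $\log\psi^{D\gamma_j}$ is a constant plus $O(\zeta^2)$. So $\la D\gamma_j,\sigma_\delta\ra$ is $O(\zeta)$ for $\delta\in V$, and $O(\zeta^2)$ for $\delta\in V'$. Choose a basis of $V$ in which all vectors but the first lie in~$V'$. Choose coordinates on $\CC^n$ of which all but the first vanish on~$u$, the second being $\la D\gamma_j,\cdot\,\ra$. In the matrix of $\delta\mapsto\sigma_\delta(z)$, the $(1,1)$ entry is $O(\zeta^{-1})$, all other entries are bounded, and the second row is $(O(\zeta),O(\zeta^2),\dots,O(\zeta^2))$. So the determinant is $O(\zeta)$. But it is a nonzero constant.
\end{proof}

We now return to an arbitrary~$B$. For a partition $\pi$ as in Definition~\ref{def:tree}, let
\[
X_\pi=\{a\in(\CC^*)^\pi: a_s\ne a_{s'}\text{ whenever }i(s)\ne i(s')\}.
\]
Define $\Phi:X_\pi\to(\CC^*)^\pi$ and $\iota:T\to(\CC^*)^\pi$ by
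\[
\Phi_s(a)=-a_s^{-g_{i(s)}}\prod_{i(s')\ne i(s)}(a_s-a_{s'})^{-(B\gamma_{s'})_{i(s)}},\qquad \iota(t)_s=t_{i(s)}\,.
\]
If unknowns of the same color are allowed to coincide, then $\Phi^{-1}(\iota(t))$ is the set of solutions of~\eqref{eq:bethe} that are constant on the blocks of~$\pi$.

Let $a\in X_\pi(K)$ and $\tilde t=\Phi(a)$. Call a nonempty set $A\subset\pi$ a \emph{bunch} if it consists of all $s$ for which $a_s$ lies in some disk of $K$ not containing~$0$. For $s'\notin A$, the leading terms of $a_s$ and of $a_s-a_{s'}$ do not depend on $s\in A$. Multiply the equations $\tilde t_s=\Phi_s(a)$, raised to the powers $d_{i(s)}w_s$, over $s\in A$. The differences within $A$ cancel up to sign, because $\omega$ is skew-symmetric. Writing $a_A$ for any of the $a_s$ with $s\in A$, we obtain
\begin{equation}
\label{eq:bunch}
\prod_{s\in A}\tilde t_s^{\,d_{i(s)}w_s}\cdot a_A^{\la D\gamma_A,g\ra}\prod_{s'\notin A}(a_A-a_{s'})^{\omega(\gamma_A,\gamma_{s'})}=\pm1+(\text{terms of positive valuation}).
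\end{equation}

\begin{lemma}
\label{lem:etale}
The map $\Phi$ is finite and \'etale over a Zariski open set $W$ that meets $\iota(T)$. (The degree may be zero.)
\end{lemma}

\begin{proof}
Replacing $B$ by $\left(\begin{smallmatrix}B&-I\\ I&0\end{smallmatrix}\right)$ changes neither $\Phi$ nor $\iota(T)$, so we may assume that $B$ is invertible. Consider the finitely many types $(g+B\beta;\gamma_1,\dots,\gamma_k)$ with $\beta\in\NN^n$ and $\beta+\sum\gamma_j\le e$. Let $Z_0\subsetneq T$ be a closed set outside of which Lemma~\ref{lem:generic}(a) holds for all of them. For each type and each $j\ge1$, let $Z_j$ be the closure of the union of the sets in Lemma~\ref{lem:bubble}, taken over all tuples whose sum is $\le e$ and is proportional to~$\gamma_j$. Choose $t\in T$ such that the conclusions of Lemma~\ref{lem:generic} hold at $x=t$ for all these types.

We claim that if $a\in X_\pi(K)$ and $\Phi(a)\to\iota(t)$ as $\varepsilon\to0$, then $a$ has a limit in~$X_\pi$.

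\emph{Step 1: all $a_s$ have valuation~$0$.} Let $\rho$ be the smallest valuation that occurs. The $a_s$ of valuation $\rho$ fall into bunches according to their leading coefficients~$c_j$. Let $\gamma_j$ be the charges of these bunches, and let $h=g+\sum_{\val a_s>\rho}B\gamma_s$. Taking valuations in~\eqref{eq:bunch} gives
\[
\rho\,\Bigl\la D\gamma_j,\ h+\sum_lB\gamma_l\Bigr\ra=0.
\]
Taking leading coefficients shows that $(t,c)$ is a curve $\psi$ of type $(h;\gamma_1,\dots,\gamma_k)$. If $\rho\ne0$, then the equations~\eqref{eq:curve} are homogeneous of degree $0$ in~$c$. Rescaling $c$ then contradicts~(a). So $\rho=0$.

Suppose that a positive valuation occurs. The same computation for the smallest one produces a curve with $x=\psi_0$ that violates~(a). This is impossible, since $\psi_0\notin Z_0$.

\emph{Step 2: the bunch at each $c_j$ is monochromatic.} Suppose not. A bunch that is not monochromatic contains two distinct points, so it splits into maximal proper sub-bunches. If their charges are all proportional, then none of them is monochromatic. In that case we pass to one of them, discard the others, and repeat. We arrive at a bunch~$A$, with $\gamma_A$ proportional to~$\gamma_j$, whose maximal sub-bunches have charges $\beta_1,\dots,\beta_r$ that are not all proportional. Their points have the form $a_*+c'_l\,\varepsilon^{\rho'}+\cdots$, where $\rho'>0$ and the $c'_l$ are distinct. We choose $a_*$ so that all $c'_l\ne0$.

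Apply~\eqref{eq:bunch} to the $l$th sub-bunch. Its differences with the other sub-bunches and with the discarded bunches have positive valuation, and the discarded charges are positive multiples of~$\gamma_A$. So the valuation of the left side is a positive multiple of $\omega(\beta_l,\gamma_A)$, which must therefore vanish. Then the discarded bunches do not contribute to the leading coefficient, and we get
\[
\psi_j^{D\beta_l}\prod_{l'\ne l}(c'_l-c'_{l'})^{\omega(\beta_l,\beta_{l'})}=\pm1.
\]
Thus $(\psi_j,c')$ is a curve as in Lemma~\ref{lem:bubble}, and $\psi_j\in Z_j$. This contradicts~(b), and the claim is proved.

Take the closure of the graph of $\Phi$ in $(\mathbb P^1)^\pi\times(\CC^*)^\pi$. Each of its boundary points is the limit of a $K$-point of the graph. By the claim, the image of the boundary in $(\CC^*)^\pi$, which is closed, misses $\iota(t)$. So $\Phi$ is proper over a Zariski neighborhood of~$\iota(t)$.

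It remains to check that $d\Phi$ is injective at each $a\in\Phi^{-1}(\iota(t))$. The distinct values $c_j$ of the $a_s$ form a curve with $x=t$. Let $\delta a\in\ker d\Phi$. If $a_s=a_{s'}=c_j$, then subtracting the linearized equations for $s$ and~$s'$ gives $\kappa_j(\delta a_s-\delta a_{s'})=0$. By~(c), $\delta a$ is a deformation of the curve, and by~(a) it is zero.
\end{proof}

Call $a\in X_\pi(K)$ \emph{small} if all $a_s$ have positive valuation. A \emph{chamber} is a connected component of the complement in $\RR^\pi$ of the hyperplanes $\sum_{s\in A}d_{i(s)}w_s\tilde p_s=0$, for $\varnothing\ne A\subset\pi$. Shrinking~$W$, we assume that it is the complement of a hypersurface.

\begin{lemma}
\label{lem:chamber}
For $\tilde t\in W(K)$ with $\val\tilde t$ in a given chamber, the number of small points in $\Phi^{-1}(\tilde t)$ does not depend on~$\tilde t$.
\end{lemma}

\begin{proof}
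No point of the fiber has $\min_s\val a_s=0$. Otherwise we could apply~\eqref{eq:bunch} to the bunch with a given nonzero constant term, and find that $\val\tilde t$ lies on one of the hyperplanes.

Let $\lambda=(\lambda_s)$ be indeterminates. The product of $1+\sum_s\lambda_sa_s$ over $a\in\Phi^{-1}(\tilde t)$ is regular in $\tilde t\in W$. After multiplication by a unit on~$W$, it becomes a polynomial $H(\tilde t,\lambda)$. By Gauss's lemma, the terms of $H(\tilde t,\cdot\,)$ whose coefficients have least valuation all have the same degree in~$\lambda$. This degree is the number of points of the fiber that are not small.

Now let $\tilde t=t_0+u$, where $t_0\in K^\pi$ is fixed and $u$ has valuation $\rho\in\QQ^\pi$ and generic leading coefficients. The valuations of the coefficients of $H(\tilde t,\cdot\,)$ are continuous, rational, piecewise linear functions of~$\rho$. So the degree above is constant along a rational segment of values of~$\rho$, as long as $\val\tilde t$ stays in the chamber. Indeed, at a point where it changed, two different degrees would attain the least valuation.

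First take for $t_0$ the given point, and decrease $\rho$ from a very large value to $\val t_0$. This replaces $t_0$ by a point with the same valuation and generic leading coefficients. Then take $t_0=0$ and move $\rho$ within the chamber.
\end{proof}

\begin{lemma}
\label{lem:hensel}
If $\tilde p=\val\tilde t$ is generic, then the number of small points in $\Phi^{-1}(\tilde t)$ is the sum of the multiplicities of the trees solving~$\tilde p$.
\end{lemma}

\begin{proof}
Let $a$ be a small point of the fiber. The $a_s$ are distinct, since the $\tilde t_s$ are. Together with $a_0=0$, they determine a rooted tree with depths $\ell_{s\wedge s'}=\val(a_s-a_{s'})$. These depths satisfy~\eqref{eq:trop}, which we write as $\tilde p+M\ell=0$. Since $\tilde p$ is generic, $M$ has rank~$|\pi|$. So the tree is binary, and $M$ is invertible.

Conversely, fix a tree solving~$\tilde p$. Choose a representative leaf for each vertex, equal to the representative of one of its children. Let $z_v$ be the difference of the $a_s$ at the representatives of the two children of~$v$. The $z_v$ are linear coordinates, and $a$ gives our tree exactly when $\val z_v=\ell_v$ for all~$v$. In that case $a_s-a_{s'}$ equals $\pm z_{s\wedge s'}$ up to terms of higher valuation. Substitute $z_v=\varepsilon^{\ell_v}\zeta_v$. At $\varepsilon=0$, the system becomes a binomial system in the $\zeta_v\in\CC^*$ with exponent matrix~$M$. It has $|\det M|$ solutions, all simple, and each lifts uniquely by Hensel's lemma.

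To compute $\det M$, multiply row $s$ by $d_{i(s)}w_s$. Then replace the rows by their sums over the sets~$A_v$, whose indicator vectors form a basis of~$\ZZ^\pi$. By skew-symmetry, the new row $v$ is supported on $v$ and its ancestors. Its diagonal entry is $\la D\gamma_{A_v},B\gamma_{A'_v}+\delta_vg\ra$. Hence $|\det M|=\mult$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
Let $T^\circ$ be the intersection, over all~$\pi$, of the sets $\iota^{-1}(W)$. Since $p$ is $e$-generic, $\val\iota(t)$ lies in a chamber. By Lemmas \ref{lem:chamber} and~\ref{lem:hensel}, the inner sum in Theorem~\ref{th:trees} is the number of small points in $\Phi^{-1}(\iota(t))$. The coefficient $\mu(\pi)$ is the M\"obius function of the lattice of partitions of $E$ into monochromatic blocks. By M\"obius inversion, the whole sum counts the small solutions with distinct coordinates.
\end{proof}

\section{Newton polytopes}
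\label{sec:newton}

In this section, we deduce Theorem~\ref{th:main} from Theorem~\ref{th:count}.

\begin{definition}
A Laurent polynomial $P(y)$ with integer coefficients is \emph{$(B,g)$-admissible} if the following holds for all $k$ and all $c\in\ZZ^n$ with $(g+Bc)_k<0$. The sum of the terms of~$P$ with exponents in $c+\ZZ\alpha_k$ is divisible by $(1+y_k)^{-(g+Bc)_k}$.
\end{definition}

Let $f\in\UU$, and let $u\in\ZZ^m$ have first $n$ coordinates~$g$. As $\tB$ has full rank, the terms of $f$ with exponents in $u+\tB\ZZ^n$ can be written uniquely as $x^uP(\hat y)$. Since $f$ is Laurent after the mutation~$\mu_k$, the coefficient of $x_k^{-N}$ in $f$ is divisible by $(1+\hat y_k)^N$ for $N>0$. So $P$ is $(B,g)$-admissible. In particular, by~(T2), $F_{g,+}$ is $(B,g)$-admissible whenever it is a polynomial.

We need two lemmas. The first says that a regular function has a nonnegative number of zeros on a disk. It is a form of the convexity along broken lines discussed in \cite[Section~8]{GHKK}. The idea of proving it with disks comes from~\cite{KY}, where the affine case is treated.

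\begin{lemma}
\label{lem:zeros}
Let $P$ be $(B,g)$-admissible. Let $h\in\ZZ^n$ and $e\in\supp F^{B^T}_{h,p}$, where $p\in\QQ^n$ is $e$-generic for~$B^T$. Assume that $\la p,\cdot\,\ra$ attains its minimum on $\supp P$ at a single point~$c_0$. Then
\[
\la h,c_0\ra+\la e,\,g+Bc_0\ra\ \ge\ \min_{c\in\supp P}\la h,c\ra.
\]
\end{lemma}

\begin{proof}
We may assume that $e\ne0$. By Theorem~\ref{th:count} for~$B^T$, there are $t$ with $\val t=p$ and distinct nonzero $a_s$ of positive valuation such that the functions
\[
Y_i(z)=t_i\,z^{h_i}\prod_{s\in E}(z-a_s)^{b_{i(s)i}}
\]
satisfy $Y_{i(s)}(a_s)=-1$. Consider
\[
R(z)=P(Y(z))\prod_{s\in E}(z-a_s)^{g_{i(s)}}\in K(z).
\]
If $s$ has color~$k$, then the term of $R$ coming from $y^c$ has order $(g+Bc)_k$ at~$a_s$. Since $1+Y_k$ vanishes at~$a_s$, admissibility implies that $R$ has no pole there. So $R\in K[z^{\pm1}]$. Its order at $z=0$ is at least $\min_c\la h,c\ra$.

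Now give $K(z)$ the Gauss valuation, with residue field $\CC(z)$. Each $z-a_s$ has valuation $0$ and residue~$z$. The term coming from $y^c$ therefore has valuation $\la p,c\ra$. So the residue of $R/t^{c_0}$ is a nonzero multiple of~$z^N$, where $N=\la h,c_0\ra+\la e,g+Bc_0\ra$. Hence $z^N$ occurs in~$R$, and $N$ is at least the order of $R$ at~$0$.
\end{proof}

The second lemma is a weak form of the theta reciprocity of~\cite{CMMM}. We include a proof.

\begin{lemma}
\label{lem:reverse}
Let $e\in\supp F_{g,+}$. For all $r\in\QQ^n$ outside finitely many hyperplanes, there are an integer $L>0$ with $Lr\in\ZZ^n$ and a vector $e'\in\supp F_{Lr,-}$ such that
\[
L\,\la Dr,e\ra\le-\la Dg,e'\ra.
\]
\end{lemma}

\begin{proof}
Choose $r$ so that it is a generic endpoint for the broken lines of degree $\le e$. A segment from $r$ to the positive orthant crosses, among the walls with $\gamma\le e$, only those with $\la D\gamma,r\ra<0$. By~(T1), there is $e_1\le e$ in $\supp F_{g,r}$ with $\la Dr,e_1\ra\ge\la Dr,e\ra$. Take a broken line~\eqref{eq:line} of degree $e_1$ with endpoint~$r$. Its times $\tau_j$ are rational.

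Put $e_2=\sum\tau_j\beta_j$, and add up the equations $\la D\beta_j,q(\tau_j)\ra=0$. The terms $\min(\tau_j,\tau_l)\,\omega(\beta_j,\beta_l)$ cancel in pairs, leaving
\[
\la Dr,e_1\ra+\la Dg,e_2\ra=0.
\]
Consider the path
\[
q^*(\tau)=\tau\,q(1/\tau)=g+\tau r+\sum_j\min(\tau,\tau_j^{-1})\,B(\tau_j\beta_j).
\]
Since walls are cones, it crosses $\mathfrak d_j$ at the time~$\tau_j^{-1}$. Both its bend and its normal speed there are $\tau_j$ times those of~$q$. For sufficiently divisible~$L$, the path $q^*(L\tau)$ therefore has admissible bends, of total degree~$Le_2$. So $Le_2\in\supp F_{Lr,p}$ for generic $p$ near~$g$.

A segment from the negative orthant to $p$ crosses only walls with $\la D\gamma,p\ra>0$. If $p$ is close enough to~$g$, then those with $\gamma\le Le_2$ satisfy $\la D\gamma,g\ra\ge0$. By~(T1), some $e'\in\supp F_{Lr,-}$ has $\la Dg,e'\ra\le L\la Dg,e_2\ra$. This gives the required inequality.
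\end{proof}

Let $B^\vee=-B^T$. Its symmetrizer is a multiple of~$D^{-1}$, and $(B^\vee)^\vee=B$.

\begin{proposition}
\label{prop:newton}
{\rm(a)} Let $P$ be $(B,g)$-admissible. Assume that some linear form with positive coefficients attains its minimum on $\supp P$ only at~$0$. Then $\supp F^{B^\vee}_{Dg,+}\subset D\Newt P$.

{\rm(b)} If $F^{B^\vee}_{Dg,+}$ is a polynomial, then $D\supp F^B_{g,+}\subset\Newt F^{B^\vee}_{Dg,+}$.
\end{proposition}

\begin{proof}
(a) We may assume that the linear form is rational. Let $e\in\supp F^{B^\vee}_{Dg,+}$, and let $r\in\QQ^n$ be generic. Lemma~\ref{lem:reverse} for~$B^\vee$, together with~\eqref{eq:minus}, gives $e'\in\supp F^{B^T}_{-Lr,+}$ with
\begin{equation}
\label{eq:recip}
L\,\la r,D^{-1}e\ra\le-\la g,e'\ra.
\end{equation}
By Lemma~\ref{lem:zeros} with $h=-Lr$ and $c_0=0$, the right side is at most $L\max_{c\in\supp P}\la r,c\ra$. This holds for a dense set of~$r$, so $D^{-1}e\in\Newt P$.

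(b) Let $d=\det D$. Apply (a) to the matrix~$B^\vee$, its symmetrizer $dD^{-1}$, and $P=F^{B^\vee}_{Dg,+}$. We get $\supp F^B_{dg,+}\subset dD^{-1}\Newt P$. Traversing a broken line $d$ times faster shows that $d\supp F^B_{g,+}\subset\supp F^B_{dg,+}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose a linear form $\lambda$ that is injective on $\ZZ^m$ and positive on the columns of~$\tB$. The $\lambda$-minimal term of $\vartheta_u$ is~$x^u$, so the theta functions are linearly independent.

Let $0\ne f\in\UU$ have $\lambda$-minimal term $kx^u$. Write the part of $f$ supported on $u+\tB\ZZ^n$ as $x^uP(\hat y)$. The two parts of Proposition~\ref{prop:newton} give $\supp F_{g,+}\subset\Newt P$. Thus $u\in\Theta$ and $\Newt\vartheta_u\subset\Newt f$. The element $f-k\vartheta_u\in\UU$ is supported in $\Newt f$, and $\lambda$ is greater than $\lambda(u)$ on its support. Since $\Newt f$ contains finitely many lattice points, we reach $0$ after finitely many such steps.
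\end{proof}

\section{The duality conjecture}
\label{sec:duality}

\begin{definition}[cf.\ \cite{FG,GHKK}]
The \emph{Fock--Goncharov conjecture} holds for $\tB$ if $\Theta=\ZZ^m$ and the theta functions form a basis of~$\UU$.
\end{definition}

By Theorem~\ref{th:main}, the second requirement follows from the first, which depends only on~$B$. The following criterion makes no reference to scattering diagrams.

\begin{theorem}
\label{th:FG}
Let $\tB$ have full rank. The Fock--Goncharov conjecture holds for $\tB$ if and only if there is $f\in\UU$ such that the origin lies in the interior of $\Newt f$.
\end{theorem}

\begin{lemma}
\label{lem:bound}
If such an $f$ exists, then $|e|=O(\|h\|)$, uniformly over all $h\in\ZZ^n$ and $e\in\supp F^{B^T}_{h,+}$.
\end{lemma}

\begin{proof}
Let $h\ne0$. Choose a generic $p$ with coordinates between $\|h\|$ and $2\|h\|$. In the diagram of~$B^T$, take a broken line $q$ for $h$ of degree $e$ with endpoint~$p$. Put $e(\tau)=\sum_{\tau_j>\tau}\beta_j$. Choose $v_0,v\in\RR^m$ of norm $O(\|h\|)$ with $\tB^Tv_0=p$ and $\tB^Tv=h$. Viewing $\RR^n$ as a subspace of~$\RR^m$, set
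\[
\tilde q(\tau)=v_0+\tau v+\sum_j\min(\tau,\tau_j)\,\beta_j\,,\qquad\varphi(\xi)=\min_{u\in\supp f}\la\xi,u\ra.
\]
Then $\tB^T\tilde q=q$.

We claim that the piecewise linear function $\varphi\circ\tilde q$ has slope at least~$\varphi(v)$. For all but finitely many~$\tau$, the slope is $\la v+e(\tau),u\ra$ for every $u$ at which the minimum is attained. Fix such a~$u$, and let $x^uP(\hat y)$ be the part of $f$ supported on $u+\tB\ZZ^n$. Let $p'$ be a generic rational point near~$q(\tau)$. The tail of $q$ shows that $e(\tau)\in\supp F^{B^T}_{h,p'}$. If $c_0$ minimizes $\la p',\cdot\,\ra$ on $\supp P$, then $u+\tB c_0$ also attains the minimum at~$\tilde q(\tau)$. By Lemma~\ref{lem:zeros},
\[
\la v+e(\tau),\,u+\tB c_0\ra\ \ge\ \la v,u\ra+\min_{c\in\supp P}\la h,c\ra\ \ge\ \varphi(v).
\]
This proves the claim.

Hence $\varphi(\tilde q(1))\ge\varphi(v_0)+\varphi(v)$. By hypothesis, $\varphi(\xi)\le-C\|\xi\|$ for some $C>0$. So $\tilde q(1)=O(\|h\|)$. The vectors $e(1)$ and $\eta=\sum_{\tau_j\le1}\tau_j\beta_j$ are nonnegative, and their sum is $\tilde q(1)-v_0-v$. Therefore both are $O(\|h\|)$. Adding the equations $\la D^{-1}\beta_j,q(\tau_j)\ra=0$ for $\tau_j\le1$, we get
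\[
\la D^{-1}(e-e(1)),\,p\ra=-\la D^{-1}\eta,\ h+B^Te(1)\ra=O(\|h\|^2).
\]
By the choice of~$p$, it follows that $e-e(1)=O(\|h\|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:FG}]
If $\Theta=\ZZ^m$, take $f=\sum_{i=1}^m(\vartheta_{\alpha_i}+\vartheta_{-\alpha_i})$. Conversely, suppose that $f$ exists, and fix~$g$. For $e\in\supp F^{B^\vee}_{Dg,+}$, use~\eqref{eq:recip} with $r$ close to $(1,\dots,1)$. By Lemma~\ref{lem:bound}, $|e'|=O(L)$, so $e$ is bounded. Thus $F^{B^\vee}_{Dg,+}$ is a polynomial. By Proposition~\ref{prop:newton}(b), so is $F^B_{g,+}$.
\end{proof}

\begin{corollary}
\label{cor:jacobi}
If a quiver has a nondegenerate potential with a finite-dimensional Jacobian algebra, then the Fock--Goncharov conjecture holds for it, with any coefficients of full rank.
\end{corollary}

\begin{proof}
We may take principal coefficients. Derksen, Weyman and Zelevinsky attach to each representation $M$ of the quiver with potential a vector $g_M$ and a polynomial $F_M$ with constant term~$1$. Their mutation rule \cite[Lemma~5.2]{DWZ} shows that $x^{g_M}F_M(\hat y)\in\UU$. The indecomposable injective modules are finite-dimensional, and their $g$-vectors are $-\alpha_1,\dots,-\alpha_n$ \cite[Section~10]{DWZ}. Take a generic linear combination of the corresponding elements, the variables $x_1,\dots,x_m$, and the inverses of the frozen variables. Its support contains all $\pm\alpha_i$, so Theorem~\ref{th:FG} applies.
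\end{proof}

\begin{remark}
The Fock--Goncharov conjecture is a hereditary and mutation-invariant property of~$B$, in the terminology of \cite[Section~5]{FIL}. It is hereditary because the system~\eqref{eq:bethe} involves only the colors that occur in~$e$. By Example~\ref{ex:333}, it fails for every $3$-universal quiver. Theorem~\ref{th:main} nevertheless provides a basis for the upper cluster algebras of these quivers, with any coefficients of full rank.
\end{remark}

\section{Other coefficients and quantization}
\label{sec:variations}

The inclusion of Newton polytopes in Theorem~\ref{th:main} lets us pass to several related algebras.

\begin{corollary}
Each of the following rings has a basis consisting of the theta functions that it contains:
\begin{itemize}
\item the upper cluster algebra of a matrix of full rank, with any chosen set of frozen variables not inverted;
\item the ring of regular functions on the cluster $\mathcal X$-variety of an arbitrary skew-symmetrizable matrix.
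\end{itemize}
\end{corollary}

\begin{proof}
The order of vanishing along a frozen variable does not depend on the seed. So the first ring consists of the elements of $\UU$ supported in an intersection of half-spaces. For principal coefficients, the second ring consists of the elements of $\UU$ supported in the subspace $\tB\RR^n$, see \cite[Section~7]{GHKK}. Both sets are convex, so Theorem~\ref{th:main} applies.
\end{proof}

Finally, let $B$ be skew-symmetric, and fix a quantization of $\tB$ with $D=I$ in the sense of~\cite{BZ}. Davison and Mandel~\cite{DM} constructed quantum theta functions. They have coefficients in $\NN[q^{\pm1/2}]$ in every seed, have leading coefficient~$1$, and specialize to the $\vartheta_u$ at $q^{1/2}=1$. In particular they have the same supports as the~$\vartheta_u$. Those with $u\in\Theta$ therefore lie in the quantum upper cluster algebra~$\UU_q$.

\begin{corollary}
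The quantum theta functions indexed by $\Theta$ form a $\ZZ[q^{\pm1/2}]$-basis of~$\UU_q$.
\end{corollary}

\begin{proof}
Fix a polytope~$\Pi$, and let $V$ be the module of elements of $\UU_q$ supported in~$\Pi$. Membership in $\UU_q$ can be tested in the initial seed and its neighbors \cite[Theorem~5.1]{BZ}, where it amounts to divisibility by monic polynomials. So $V$ is a saturated submodule of the free module on the lattice points of~$\Pi$. Its rank therefore equals the rank of its specialization at $q^{1/2}=1$, which lies in~$\UU$. By Theorem~\ref{th:main}, this rank is at most the number of $\vartheta_u$ supported in~$\Pi$. The quantum counterparts of these $\vartheta_u$ lie in~$V$, and are unitriangular with respect to the monomials. Hence they form a basis of~$V$.
\end{proof}

\end{document}
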